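\documentclass[11pt]{article}
\usepackage[margin=1.05in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\x}{\mathbf x}
\newcommand{\y}{\mathbf y}
\newcommand{\A}{\mathbf A}
\newcommand{\eps}{\varepsilon}

\title{The operator product expansion of the $\Phi^4_3$ model\\ in the flow approach}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
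We prove Wilson's operator product expansion for the Euclidean $\Phi^4_3$ model in infinite volume, to every order and for all values of the coupling constant and the mass. We construct the correlation functions of all composite fields at distinct points, and show that each product of such fields has an asymptotic expansion in composite fields at short distance. The coefficients are polynomial in the parameters, independent of the state, and associative. The proof uses a finite ansatz for the Polchinski flow, renormalised by a localisation map, which we show to describe the interacting measure up to any power of the scale.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

In 1969, Wilson \cite{Wil69} proposed that a product of local quantum fields at nearby points can be replaced, inside any correlation function, by a series of local fields at one point:
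\begin{equation}\label{wilson}
[A_1](x_1)\cdots[A_k](x_k)\sim\sum_B c^B(x_1,\dots,x_k)\,[B](0).
\end{equation}
For a super-renormalisable model, the coefficients $c^B$ are expected to be given by perturbation theory however large the coupling is, so that all non-perturbative effects sit in the correlations of the fields $[B]$; see \cite{GM96}. This operator product expansion (OPE) has been proposed as an axiom of quantum field theory by Hollands and Wald \cite{HW10}. It is also the hypothesis under which Abdesselam \cite{Abd20} multiplies random distributions. For formal power series, it was proved by Zimmermann \cite{Zim73} and, with flow equations, by Keller and Kopper \cite{KK93}. Hollands and Kopper \cite{HK12} showed that it converges at each fixed loop order.

Much less is known for the interacting models that have actually been constructed, outside conformal field theory. Bostelmann \cite{Bos05} derives the OPE from a phase space condition, which has been checked for free fields. Iagolnitzer and Magnen \cite{IM88} obtain short distance expansions for the Gross--Neveu model at weak coupling. Short distance asymptotics for $\Phi^4_2$ are given in \cite{SZZ23}, and the singular terms for derivative fields of the sine-Gordon model in \cite{KVW25}. The $\Phi^4_3$ model has been constructed many times \cite{FO76,BFS83,GH21}. Its low powers of the field and its field equation were obtained by Feldman and R\k{a}czka \cite{FR77} at weak coupling, and by Gubinelli and Hofmanov\'a \cite{GH21} at any coupling. To our knowledge, neither the full family of composite fields nor \eqref{wilson} to all orders has been established for this model, even at weak coupling.

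Our starting point comes from singular SPDEs. The flow approach of Duch \cite{Duc25}, based on the Polchinski equation \cite{Pol84}, describes the effective force at a scale $\mu$ by finitely many non-local terms and a remainder. Bruned and Minguella \cite{BM25} reverse the usual order of this construction. They first write a renormalised ansatz, and then prove that it is coherent with the flow. A localisation map, which performs Taylor expansions in the field, turns the ansatz into a series of local expressions and identifies the counterterms. For other developments of the flow approach, we refer to \cite{DGR23,BLM26,FMM26}.

In this work, we carry this scheme from the force to the observables, where the series produced by localisation becomes the OPE. Let $A=\partial^{\alpha_1}\phi\cdots\partial^{\alpha_q}\phi$ be a monomial, of dimension $|A|=q/2+\sum_i|\alpha_i|$. We define $[A]$ by evaluating $A$ on the mollified field and adding finitely many local counterterms. We then prove that, for every half-integer $\gamma$,
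\begin{equation}\label{introope}
\prod_{i=1}^k[A_i](rx_i)=\sum_{|B|+n\le\gamma}c^{B,n}(rx_1,\dots,rx_k)\,[B](0)+O\big(r^{\gamma+\frac12-\sum_i|A_i|}|\log r|^c\big)
\end{equation}
in correlations with any composite fields placed elsewhere. Here $c^{B,n}$ is a polynomial of order $n$ in the parameters, the coupling $\lambda$ having order $1$ and the mass $m^2$ order $2$. We assume neither small coupling, nor a mass gap, nor uniqueness of the infinite volume limit.

We now describe the method. To each monomial we associate an ansatz $\Pi A$, which solves the linearised Polchinski equation order by order. A product of such objects is followed along the flow until the scale exceeds the distance between the points. There it is localised and compared with the $\Pi B$. This part of the argument is deterministic and involves no cut-off.

The difficulty is to show that these expansions, which need not converge, say something about the measure. The error $R$ between the true effective force and its ansatz solves a linear equation. The coefficient of this equation is integrable over the scales unless the field is large. Correlation inequalities show that a large field at scale $\mu$ has probability smaller than any power of $\mu$. On that event, it is enough to bound the true force by \emph{some} negative power of $\mu$, and such a bound follows by writing the force as a conditional expectation of a linear function. Gronwall's lemma then makes $R$ smaller than any prescribed power of $\mu$, without a cluster expansion.

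Several ingredients are borrowed. The probabilistic form of the flow is reviewed in \cite{BBD24}. Correcting an approximate solution of the flow by a backward equation is an idea that we take from Gubinelli and Meyer \cite{GM24}. Local observables are viewed as martingales in the scale by Bailleul, Chevyrev and Gubinelli \cite{BCG23}. The mixed boundary conditions of Proposition \ref{fusion} adapt those of \cite{KK93,HK12}, and the use of heat kernel smoothing to define composite fields is in the spirit of \cite{LW11}.

Section \ref{secflow} introduces the model and its exact flow. Sections \ref{sectools} and \ref{secansatz} are deterministic, and Section \ref{secmain} returns to the measure. The principal statements are:
\begin{itemize}
\item Definition \ref{eval}: the ansatz for composite fields.
\item Proposition \ref{fusion}: localisation of an arbitrary solution of the flow.
\item Theorem \ref{coherence}: coherence of the ansatz with the measure, to all orders.
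\item Theorem \ref{composite}: construction of all composite fields.
\item Theorem \ref{ope}: the operator product expansion and its associativity.
\end{itemize}

\section{The model and its flow in brief}\label{secflow}

Let $\eps\le1\le L$, with $L/\eps$ an even integer. On the torus $(\eps\Z/L\Z)^3$ we write $\int$ for $\eps^3\sum$, $\partial^\alpha$ for discrete derivatives and $\Delta$ for the nearest neighbour Laplacian. On this torus as well as on $\R^3$, we denote by $p_t$ the kernel of $e^{t\Delta}$ and set
\[
C_t=\int_0^tp_s\,ds,\qquad\mu=\sqrt t .
\]
The relation $\mu=\sqrt t$ is in force throughout, and $C_t^j$ is a pointwise power. The kernel $C_t$ plays the role of $G-G_\mu$ in \cite{BM25}. We use the standard bounds, uniform in $\eps$, $L$ and $t\le1$,
\begin{equation}\label{heat}
\|\partial^\alpha p_t\|_{L^1}+\mu^3\|\partial^\alpha p_t\|_{L^\infty}\lesssim\mu^{-|\alpha|},\qquad C_t(y)\lesssim\frac{e^{-c|y|}}{|y|+\eps}.
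\end{equation}
Let $a$ be the Green function of $-\Delta$ on $\eps\Z^3$ at the origin, let $b=\int C_1^3$, and put
\[
a_t=a-C_t(0),\qquad b_t=b-\int C_t^3=3\int_t^1\!\!\int C_s^2p_s\,ds .
\]
Since $\int C_t^2=\int_0^t\int_0^tp_{s+s'}(0)\,ds\,ds'$, we get
\begin{equation}\label{kernels}
\int C_t=\mu^2,\qquad\int C_t^2+\int|y|C_t^3\lesssim\mu,\qquad|a_t|\lesssim\mu^{-1},\qquad|b_t|\lesssim|\log t| .
\end{equation}
On $\R^3$ we define $a_t=\int_t^\infty p_s(0)\,ds$, and $b_t$ by its second expression. They are constant multiples of $\mu^{-1}$ and $\log t$. For fixed $t$, as $\eps\to0$ and $L\to\infty$, the lattice quantities converge to those on $\R^3$. This holds in $L^1\cap L^2$ for $\partial^\alpha p_t$ by the local limit theorem, and in $L^1$ for $C_t$, $C_t^2$ and $|y|C_t^3$ by dominated convergence. It also holds for $a_t$ and $b_t$.

\begin{definition}\label{measure}
Let $\lambda>0$ and $m^2\in\R$. A \emph{$\Phi^4_3$ measure} is any weak limit $\nu$ on $\mathcal S'(\R^3)$, along a sequence with $\eps\to0$, $L\to\infty$ and $m_\eps^2\to m^2$, of the probability measures proportional to
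\[
\exp\Big(-\frac12\int|\nabla\phi|^2-V(\phi)\Big)d\phi,\qquad V(\phi)=\int\frac\lambda4\phi^4+\frac12\big(m_\eps^2-3\lambda a+6\lambda^2b\big)\phi^2 .
\]
A lattice field is extended periodically and acts by $\phi(f)=\eps^3\sum_{x\in\eps\Z^3}\phi(x)f(x)$.
\end{definition}

These are the usual counterterms, up to a bounded shift of the mass. Limits exist and are non-Gaussian: see \cite{BFS83} for weak coupling, and \cite[Theorem 1.1]{GH21} for all parameters. We fix a limit $\nu$ and a sequence converging to it. Constants may depend on this sequence, but are uniform along it. We write $\|\cdot\|_p$ for the $L^p$ norm of a random variable.

Apart from integration by parts, we use three classical properties of the lattice measures. The first Griffiths inequality \cite{GJ87} says that all moments $\E[\phi(x_1)\cdots\phi(x_k)]$ are non-negative. Newman's inequality \cite{New75} says that $\E\phi(g)^{2k}\le(2k-1)!!\,(\E\phi(g)^2)^k$ for $g\ge0$. The infrared bound \cite{FSS76} says that $\E\phi(g)^2\le\int g\,(-\Delta)^{-1}g$ if $\int g=0$.

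\begin{lemma}\label{moments}
Under the lattice measures and under $\nu$, for all $p<\infty$ and $\mu\in(0,1]$,
\[
\|\phi(f)\|_p\lesssim\mu^{-1/2}\|f\|_{L^1}+\mu\|f\|_{L^2}.
\]
\end{lemma}

\begin{proof}
Let $\bar\phi$ be the average of $\phi$ over the torus, and fix a test function $g\ge0$ of integral one. The variables $\phi(g)$ are tight and $\E\phi(g)^4\le3(\E\phi(g)^2)^2$, so $\E\phi(g)^2$ is bounded by the Paley--Zygmund inequality. Distinct Fourier modes are uncorrelated, hence $\E\bar\phi^2$ is bounded too.

By the inequalities of Griffiths and Newman, it suffices to prove the claim for $p=2$ and $f\ge0$. The infrared bound gives
\[
\E\phi(f)^2\lesssim\|f\|_{L^1}^2\,\E\bar\phi^2+L^{-3}\sum_{k\ne0}|k|^{-2}|\hat f(k)|^2 .
\]
We use $|\hat f|\le\|f\|_{L^1}$ for $|k|\le1/\mu$, and Parseval's identity for $|k|>1/\mu$. The resulting bound passes to the limit.
\end{proof}

The rest of this section applies both on the lattice and on $\R^3$. Given a cylindrical Wiener process $\beta$ independent of $\phi$, we define the coarse-grained field
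\[
\phi_t=p_t*\phi+Z_t,\qquad Z_t=\int_0^tp_{t-s/2}*d\beta_s .
\]
It solves $d\phi_t=\Delta\phi_t\,dt+p_{t/2}*d\beta_t$, and $Z_t$ has covariance $p_t*C_t$. Let $\zeta_t$ be the Gaussian field such that $C_t*\zeta_t=Z_t$. It is smooth, because $1/\hat C_t\le t^{-1}+\omega$, where $\omega$ is the symbol of $-\Delta$. We have
\begin{equation}\label{zeta}
\E[\zeta_s(x)Z_t(y)]=p_t(x-y)\quad(s\le t),\qquad\Delta\phi_t+\zeta_t=p_t*(\Delta\phi+\zeta_t),
\end{equation}
the second identity coming from $\Delta C_t=p_t-\delta$. We call
\[
W_t=\E[\Delta\phi_t+\zeta_t\mid\phi_t]
\]
the \emph{exact force}. Lemma \ref{moments}, \eqref{heat} and Jensen's inequality give, for $t\le1$ and all $p<\infty$,
\begin{equation}\label{apriori}
\|\partial^\alpha\phi_t(x)\|_p\lesssim\mu^{-1/2-|\alpha|},\qquad\|\partial^\alpha W_t(x)\|_p\lesssim\mu^{-5/2-|\alpha|}.
\end{equation}

A polynomial functional of the field is \emph{regular} if it is continuous for one of the Hilbert norms $(\sum_{|\alpha|\le k}\|(1+|y|)^{-4}\partial^\alpha\phi\|_{L^2}^2)^{1/2}$. On the lattice, every polynomial is regular. We identify a functional $U$ with the field $U[\phi](x)=U[\phi(x+\cdot)]$. With $D$ the Fr\'echet derivative and $g_z=p_{t/2}(\cdot-z)$, we set
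\begin{gather*}
\Lambda_tP=\frac12\int D^2P\cdot(g_z,g_z)\,dz,\qquad\Gamma_t(P,Q)=\int(DP\cdot g_z)(DQ\cdot g_z)\,dz,\\
\cB_t(U,P)=DP\cdot(p_t*U).
\end{gather*}
Note that $\Lambda_t(PQ)=P\Lambda_tQ+Q\Lambda_tP+\Gamma_t(P,Q)$. Up to a sign, $\cB_t$ is the operator represented by grafting in \cite{BM25}. Inside expectations and $L^p$ norms, a functional with index $t$ is evaluated at $\phi_t$.

\begin{proposition}\label{exact}
Let $0<s<t\le1$ and let $(P_\sigma)$ be a $C^1$ family of regular polynomials. Then
\begin{align}
P_t[\phi_t]-\E[P_s\mid\phi_t]&=\int_s^t\E\big[(\partial_\sigma-\Lambda_\sigma)P_\sigma+DP_\sigma\cdot W_\sigma\,\big|\,\phi_t\big]\,d\sigma,\label{ito}\\
W_t&=\E[p_{t-s}*W_s\mid\phi_t].\label{mart}
\end{align}
On the lattice, we also have $W_t=\E[p_t*\nabla V(\phi)\mid\phi_t]$, where $\nabla V$ is the $L^2$ gradient.
\end{proposition}

\begin{proof}
It suffices to test against $G=e^{i\phi_t(f)}$. Then $G_\sigma=\E[G\mid\phi_\sigma]$ is a deterministic multiple of $e^{i\phi_\sigma(p_{t-\sigma}*f)}$, and it is a bounded martingale. On $[s,t]$, the process $\phi_\sigma$ is a semimartingale with finite moments in each of the Hilbert spaces above. It\^o's formula gives
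\[
\frac d{d\sigma}\E[P_\sigma G_\sigma]=\E\big[G_\sigma(\partial_\sigma P_\sigma+DP_\sigma\cdot\Delta\phi_\sigma+\Lambda_\sigma P_\sigma)+\Gamma_\sigma(P_\sigma,G_\sigma)\big].
\]
By \eqref{zeta} and Gaussian integration by parts at fixed $\phi$,
\[
\E[G_\sigma\,DP_\sigma\cdot\zeta_\sigma]=\E[2G_\sigma\Lambda_\sigma P_\sigma+\Gamma_\sigma(P_\sigma,G_\sigma)].
\]
Eliminating $\Gamma_\sigma$ and conditioning on $\phi_\sigma$ proves \eqref{ito}.

By \eqref{zeta}, the centred Gaussian field $\zeta_s-\zeta_t$ is independent of $(\phi,Z_t)$. Hence
\[
W_t=\E[p_t*(\Delta\phi+\zeta_s)\mid\phi_t]=\E[p_{t-s}*(\Delta\phi_s+\zeta_s)\mid\phi_t].
\]
This is \eqref{mart}, since $\phi_t$ is a function of $\phi_s$ and of the increments of $\beta$ after time $s$. Finally, on the lattice, integrating by parts in $\phi$ and then in $Z_t$ gives $\E[G(\nabla V-\Delta\phi)]=\E[p_t*\nabla G]=\E[G\zeta_t]$.
\end{proof}

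Let $(U_t)$ be a $C^1$ family of regular polynomials, thought of as an ansatz for the force. We define its remainder and its defect by
\[
R_t=W_t-p_t*U_t[\phi_t],\qquad\cE_t=(\partial_t-\Lambda_t)U_t+\cB_t(U_t,U_t),
\]
and we set $\rho_{k,p}(t)=\max_{|\alpha|\le k}\sup_x\mu^{|\alpha|}\|\partial^\alpha R_t(x)\|_p$. Proposition \ref{exact} yields
\[
R_t=\E[p_{t-s}*R_s\mid\phi_t]-\int_s^t\E\big[p_t*(\cE_\sigma+DU_\sigma\cdot R_\sigma)\,\big|\,\phi_t\big]\,d\sigma .
\]
If $\rho_{0,2}(s)\to0$ as $s\to0$, we deduce, by putting the derivatives on the heat kernels, that
\begin{equation}\label{volterra}
\rho_{k,2}(t)\lesssim\int_0^t\sup_x\big\|\cE_s(x)+DU_s(x)\cdot R_s\big\|_2\,ds\qquad\text{for every }k.
\end{equation}

\section{Tools on polynomial functionals}\label{sectools}

In this section and the next, we work on $\R^3$ and $t$ ranges over $(0,\infty)$. The symbol $\lessapprox$ denotes an inequality up to a constant and a power of $2+\sum|\log\ell|$, where $\ell$ runs over the scales ($\mu$, $\mu'$, $r$) occurring in the statement.

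\subsection{Quasi-local functionals}

Our polynomials act on smooth functions whose derivatives grow at most polynomially. For a finite set $\x\subset\R^3$, let
\[
\|\phi\|_{\x,\mu}^{k,w}=\max_{x\in\x}\max_{|\alpha|\le k}\sup_y\,(1+|y|)^{-w}\mu^{1/2+|\alpha|}|\partial^\alpha\phi(x+\mu y)| .
\]

\begin{definition}
For a family of polynomials $P$ of bounded degree, we write $P=O_{\x,\mu}(h)$ if there is $k$ such that, for every $w\ge4$, we have $|P[\phi]|\lessapprox h$ on the unit ball of $\|\cdot\|_{\x,\mu}^{k,w}$. A single polynomial is \emph{quasi-local} if it is $O_{0,1}(1)$.
\end{definition}

By polarisation, the same bound holds for the multilinear forms associated with $P$. Quasi-local polynomials are regular. The Sobolev embedding on cubes of side $\mu$ gives, for a random smooth function $R$ and $p\ge2$,
\begin{equation}\label{sobolev}
\big\|\,\|R\|_{\x,\mu}^{k,4}\big\|_p\lesssim\max_{|\alpha|\le k+2}\sup_y\mu^{1/2+|\alpha|}\|\partial^\alpha R(y)\|_p .
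\end{equation}
By \eqref{apriori}, all moments of $\|\phi_t\|_{\x,\mu}^{k,4}$ are therefore bounded for $t\le1$. In particular, $P=O_{\x,\mu}(h)$ implies $\|P[\phi_t]\|_p\lessapprox h$.

\begin{lemma}\label{rules}
Let $P=O_{\x,\mu}(h)$, $Q=O_{\y,\mu}(h')$ and $U=O_{0,\mu}(h'')$.
\begin{enumerate}
\item[(i)] We have $P=O_{\x',\mu'}(h)$ if $\x'\supset\x$ and $\mu'\ge\mu$. If $\x$ lies within distance $\lesssim\mu$ of the origin, then $P=O_{0,\mu}(h)$.
\item[(ii)] We have $\Lambda_tP=O_{\x,\mu}(\mu^{-2}h)$ and $\cB_t(U,P)=O_{\x,\mu}(\mu^{1/2}hh'')$.
\item[(iii)] We have $PQ=O_{\x\cup\y,\mu}(hh')$ and, for every $v$,
\[
\Gamma_t(P,Q)=O_{\x\cup\y,\mu}\big(\mu^{-2}hh'(1+\operatorname{dist}(\x,\y)/\mu)^{-v}\big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Item (i) and the bound on $PQ$ are comparisons of norms. For $\Lambda_t$ and $\Gamma_t$, we use
\[
\|g_z\|_{\x,\mu}^{k,w}\lesssim\mu^{-5/2}(1+\operatorname{dist}(z,\x)/\mu)^{-w}
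\]
and integrate over $z$. Increasing $w$ enlarges the unit ball, so we may take $w\ge v$. For $\cB_t$, let $q$ be the degree of $U$. If $\|\phi\|_{\x,\mu}^{k,w}\le1$, then $|U[\phi](y)|\lessapprox h''(1+\operatorname{dist}(y,\x)/\mu)^{qw}$. Hence $\|p_t*U[\phi]\|_{\x,\mu}^{k,(q+1)w}\lessapprox\mu^{1/2}h''$, and we apply the bound on $DP$ with weight $(q+1)w$.
\end{proof}

\subsection{The localisation map}

A \emph{monomial} is a functional $B[\phi]=\partial^{\alpha_1}\phi(0)\cdots\partial^{\alpha_q}\phi(0)$, with $q\ge0$. Its dimension is $|B|=q/2+\sum_i|\alpha_i|$. There are finitely many monomials of each dimension, and $B=O_{0,\mu}(\mu^{-|B|})$. Let $S_\mu\phi=\mu^{1/2}\phi(\mu\,\cdot)$, so that $B\circ S_\mu=\mu^{|B|}B$.

\begin{definition}
For a quasi-local $P$, let $\ell_B(P)$ be the unique numbers such that $P[\phi]=\sum_B\ell_B(P)B[\phi]$ whenever $\phi$ is a polynomial function on $\R^3$. For $\gamma\in\frac12\Z$, we set
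\[
M_\gamma P=\sum_{|B|\le\gamma}\ell_B(P)B .
\]
\end{definition}

This is the truncated counterpart, on functionals, of the map $M_{\mathrm{loc}}$ that acts on trees in \cite{BM25}. It preserves the degree in $\phi$ and commutes with composition by $S_\mu$.

\begin{example}
If $P[\phi]=\phi(0)(C_t*\phi)(0)$, then $M_3P=t\,\phi^2+\frac12t^2\phi\Delta\phi$.
\end{example}

\begin{lemma}\label{taylor}
If $P=O_{0,\mu'}(h)$ and $\mu'\le\mu$, then
\[
|\ell_B(P)|\lessapprox(\mu')^{|B|}h,\qquad(1-M_\gamma)P=O_{0,\mu}\big((\mu'/\mu)^{\gamma+1/2}h\big).
\]
\end{lemma}

\begin{proof}
By scaling, we may take $\mu'=1$, and we may take $P$ homogeneous of degree $q$. The first bound follows by evaluating the multilinear form on the functions $y^\alpha$. For the second, let $\theta=1/\mu$ and $\psi=S_\mu\phi$, so that $P[\phi]=\theta^{q/2}P[\psi(\theta\,\cdot)]$. For $\theta\in[0,1]$ we have
\[
\|\partial_\theta^i\psi(\theta\,\cdot)\|_{0,1}^{k,w+i}\lesssim\|\psi\|_{0,1}^{k+i,w}.
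\]
Let $i\ge0$ be the least integer with $q/2+i>\gamma$, and apply Taylor's formula to $\theta\mapsto P[\psi(\theta\,\cdot)]$ at $0$. The terms of order less than $i$ give $M_\gamma P[\phi]$. The remainder contributes $\lessapprox h\theta^{q/2+i}\le h\theta^{\gamma+1/2}$.
\end{proof}

\subsection{Integration over the scales}

A family $(P_t)_{t>0}$ is \emph{scaling of exponent} $e\in\frac12\Z$ if it is a finite sum
\[
P_t=\mu^e\sum_j(\log t)^jP_j\circ S_\mu
\]
with $P_j$ quasi-local. Then $P_t=O_{0,\mu}(\mu^e)$. A change of variables shows that $t\Lambda_tP_t$ is scaling of exponent $e$. If $U$ is scaling of exponent $j-5/2$, then $t\cB_t(U_t,P_t)$ is scaling of exponent $e+j$.

\begin{lemma}\label{primitive}
Let $tQ_t$ be scaling of exponent $e$, and let numbers $\kappa_B$ be given for $|B|=-e$. There is a unique scaling family $P$ of exponent $e$ such that $\partial_tP_t=Q_t$ and $\ell_B(P_t)|_{t=1}=\kappa_B$ for $|B|=-e$.
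\end{lemma}

\begin{proof}
We set
\[
P_t=\int_0^t(1-M_{-e})Q_s\,ds-\int_t^\infty M_{-e-1/2}Q_s\,ds+\sum_{|B|=-e}\Big(\kappa_B+\int_1^t\ell_B(Q_s)\,ds\Big)B .
\]
The integrals converge by Lemma \ref{taylor}, and the substitution $s=\theta^2t$ shows that $P$ is scaling. The difference $P'$ of two solutions does not depend on $t$. Since $\ell_B(P')$ is $\mu^{e+|B|}$ times a polynomial in $\log t$, it vanishes for $|B|\ne-e$, and it vanishes for $|B|=-e$ by assumption. Thus $P'=(1-M_{-e})P'=O_{0,1}(\mu^{1/2})$ for all $\mu\le1$, so $P'=0$.
\end{proof}

\section{Evaluation map and localisation}\label{secansatz}

\subsection{The force and the composite fields}

Let $H_1=\phi$, $H_2=\phi^2-a_t$ and $H_3=\phi^3-3a_t\phi$. The first two orders of the force are
\begin{equation}\label{U12}
\begin{split}
U_t^{(1)}&=\lambda H_3,\\
U_t^{(2)}&=(m^2+6\lambda^2b_t)\phi-3\lambda^2H_2\,(C_t*H_3)-9\lambda^2H_1\,(C_t^2*H_2)\\
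&\qquad-6\lambda^2\int C_t(y)^3\big(\phi(\cdot+y)-\phi\big)\,dy .
\end{split}
\end{equation}
The operator $\partial_t-\Lambda_t$ annihilates each $H_i$, and it maps $H_i(x)H_j(y)$ to $-ij\,p_t(x-y)H_{i-1}(x)H_{j-1}(y)$, where $H_0=1$. When it is applied to $U^{(2)}$, the terms containing $C_tp_t$ and $C_t^2p_t$ cancel in pairs, and only $-3\lambda^2H_2\,(p_t*H_3)$ remains. Hence
\begin{equation}\label{flowU}
(\partial_t-\Lambda_t)U^{(n)}+\sum_{j=1}^{n-1}\cB_t(U^{(j)},U^{(n-j)})=0
\end{equation}
for $n=1,2$. The same computation is valid on the lattice.

On $\R^3$, the families $U^{(1)}$ and $U^{(2)}$ are scaling of exponents $-3/2$ and $-1/2$. For $n\ge3$, we define $U^{(n)}$ as the unique solution of \eqref{flowU} that is scaling of exponent $n-5/2$. To obtain it, we note that $\Lambda_t$ lowers the degree in $\phi$ by two. We can thus apply Lemma \ref{primitive} to the homogeneous components one at a time, by increasing $n$ and, for fixed $n$, by decreasing degree. We call this the \emph{standard induction}. It has finitely many steps for each $n$.

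\begin{definition}
A \emph{solution} on an interval is a sequence $P=(P^{(n)})_{n\ge0}$ of $C^1$ families of quasi-local polynomials, each of bounded degree, such that
\[
(\cL P)^{(n)}:=(\partial_t-\Lambda_t)P^{(n)}+\sum_{j=1}^n\cB_t(U^{(j)},P^{(n-j)})=0 .
\]
It has \emph{size $(h,\delta)$ at $\x$}, with $h$ independent of $t$, if $P_t^{(n)}=O_{\x,\mu}(h\mu^{n-\delta})$ for every $n$. We write $P^{\le N}=\sum_{n\le N}P^{(n)}$.
\end{definition}

Solutions form a vector space. It is stable under translations, and under the shift $(\tau P)^{(n)}=P^{(n-1)}$, with $P^{(-1)}=0$. By the standard induction, quasi-local data at one time $t_0>0$ determine a unique solution on $(0,\infty)$.

\begin{definition}[Evaluation map]\label{eval}
For a monomial $A$, we let $\Pi A$ be the unique solution such that $\Pi^{(n)}A$ is scaling of exponent $n-|A|$ and, at $t=1$,
\[
\ell_B(\Pi_1^{(n)}A)=\mathbf 1_{B=A}\qquad\text{whenever }|B|=|A|-n .
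\]
We write $\Pi A(x)$ for its translate to $x$. It has size $(1,|A|)$ at $x$.
\end{definition}

Existence and uniqueness follow from Lemma \ref{primitive} and the standard induction. Both $U^{(n)}$ and $\Pi^{(n)}A$ are polynomials \emph{of order $n$} in the parameters, that is, linear combinations of the $\lambda^i(m^2)^j$ with $i+2j=n$.

\begin{example}\label{exeval}
At order zero, $\Pi_t^{(0)}A=\exp(-\int_t^\infty\Lambda_s\,ds)A$ is a Wick ordering of $A$. It equals $A$ plus monomials of lower degree and of dimension at most $|A|-1$. Next, with $U^{(0)}=0$, equation \eqref{flowU} says that $U$ is a solution. By uniqueness,
\begin{equation}\label{phiU}
\Pi\phi=\phi-C_t*U,\qquad U=\lambda\,\tau\Pi(\phi^3)+(m^2+c_0\lambda^2)\,\tau^2\Pi\phi,
\end{equation}
where the number $c_0$ is defined by $\ell_\phi(U_1^{(2)})=m^2+c_0\lambda^2$.
\end{example}

\subsection{Products of solutions}

Sequences are multiplied as formal power series. A product of solutions fails to be a solution only because of $\Gamma_t$, which is negligible while the scale is below the distance between the points.

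\begin{lemma}\label{product}
Let $P_1,\dots,P_k$ be solutions on $(0,r^2]$, with $P_i$ of size $(h_i,\delta_i)$ at $\x_i$. Suppose that the sets $\x_i$ are at mutual distances $\gtrsim r$. Put $h=\prod h_i$, $\delta=\sum\delta_i$ and $\x=\bigcup\x_i$. There is a solution
\[
P_1\star\dots\star P_k=P_1\cdots P_k+J
\]
such that $J_t^{(n)}=O_{\x,\mu}(h\mu^{n-\delta}(\mu/r)^v)$ for all $n$, $v$ and $\mu\le r$. It has size $(h,\delta)$ at $\x$ on $(0,r^2]$. It is the only solution whose difference with $P_1\cdots P_k$ tends to zero as $t\to0$, for each order and each $\phi$.
\end{lemma}

\begin{proof}
We have $\cL(P_1\cdots P_k)=-K$, where $K=\sum_{i<j}\Gamma_t(P_i,P_j)\prod_{l\ne i,j}P_l$. By Lemma \ref{rules}(iii),
\[
K_t^{(n)}=O_{\x,\mu}\big(h\mu^{n-\delta-2}(\mu/r)^v\big)\qquad\text{for every }v.
\]
We solve $\cL J=K$ by the standard induction, integrating from $t=0$. At each step, the derivative of the new component obeys the same bound as $K^{(n)}$, by Lemma \ref{rules}(ii). For large $v$ this bound is integrable at $0$, and Lemma \ref{rules}(i) gives the claim for that component. For uniqueness, consider a solution that tends to zero. In the standard induction, each of its components is constant in $t$, hence zero.
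\end{proof}

By uniqueness, $\star$ is multilinear and commutes with $\tau$. It is also associative, since $J$ decays faster than any power of $\mu$ while the other factors grow at most like a power.

\subsection{Localisation at large scales}

The next result says that every solution, seen from far away, is a series in the $\Pi B$. Its coefficients will provide both the counterterms and the OPE.

\begin{proposition}\label{fusion}
Let $X$ be a solution such that $X_{r^2}^{(n)}=O_{0,r}(hr^n)$ for every $n$. There are numbers $c^{B,j}=c^{B,j}(X)$, with $|c^{B,j}|\lessapprox hr^{|B|+j}$, such that for every $\gamma\in\frac12\Z$ the solution
\begin{equation}\label{Y}
Y=X-\sum_{|B|+j\le\gamma}c^{B,j}\,\tau^j\Pi B
\end{equation}
has size $(hr^{\gamma+1/2},\gamma+\frac12)$ at $0$ on $[r^2,\infty)$. The $c^{B,j}$ are determined by the resulting decay as $t\to\infty$. They are linear in $X$ and depend only on $X^{(0)},\dots,X^{(j)}$.
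\end{proposition}

\begin{proof}
We first fix $\gamma$. Let $Y^{(n,q)}$ be the part of $Y^{(n)}$ of degree $q$ in $\phi$. We use the standard induction. At step $(n,q)$, we choose the $c^{B,n}$ with $B$ of degree $q$ and $|B|\le\gamma-n$, and we prove
\begin{equation}\label{Ybound}
Y_t^{(n,q)}=O_{0,\mu}\big(h\mu^n(r/\mu)^{\gamma+1/2}\big),\qquad\mu\ge r .
\end{equation}
By Example \ref{exeval}, $Y^{(n,q)}=\tilde Y-\sum_Bc^{B,n}B$, where the sum is over the new coefficients and $\tilde Y$ involves only coefficients already chosen. The bounds on the latter give $\tilde Y_{r^2}=O_{0,r}(hr^n)$. Since $Y$ is a solution, $Q_t=\partial_t\tilde Y_t$ is the part of degree $q$ of
\[
\Lambda_tY^{(n,q+2)}-\sum_{j=1}^n\cB_t(U^{(j)},Y^{(n-j)}).
\]
The induction hypothesis and Lemma \ref{rules}(ii) give $Q_t=O_{0,\mu}(h\mu^{n-2}(r/\mu)^{\gamma+1/2})$.

\emph{The local part.} By Lemma \ref{taylor},
\[
|\ell_B(Q_t)|\lessapprox t^{-1}hr^{\gamma+1/2}\mu^{|B|+n-\gamma-1/2},
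\]
which is integrable at infinity when $|B|\le\gamma-n$. We set
\begin{equation}\label{cdef}
c^{B,n}=\ell_B(\tilde Y_{r^2})+\int_{r^2}^\infty\ell_B(Q_s)\,ds .
\end{equation}
Then $|c^{B,n}|\lessapprox hr^{|B|+n}$, and $M_{\gamma-n}Y_t^{(n,q)}=-\int_t^\infty M_{\gamma-n}Q_s\,ds$ satisfies \eqref{Ybound}. No other choice is possible, because \eqref{Ybound} forces $\ell_B(Y_t^{(n,q)})\to0$ for these $B$.

\emph{The non-local part.} We have
\[
(1-M_{\gamma-n})Y_t^{(n,q)}=(1-M_{\gamma-n})\tilde Y_{r^2}+\int_{r^2}^t(1-M_{\gamma-n})Q_s\,ds .
\]
By Lemma \ref{taylor}, this is $O_{0,\mu}$ of
\[
hr^n\Big(\frac r\mu\Big)^{\gamma-n+1/2}+\int_r^\mu h\ell^n\Big(\frac r\ell\Big)^{\gamma+1/2}\Big(\frac\ell\mu\Big)^{\gamma-n+1/2}\frac{d\ell}\ell=h\mu^n\Big(\frac r\mu\Big)^{\gamma+1/2}\Big(1+\log\frac\mu r\Big).
\]
This closes the induction.

It remains to see that the coefficients do not depend on $\gamma$. Take those obtained for some $\gamma'>\gamma$. Each term $c^{B,j}\tau^j\Pi B$ with $|B|+j>\gamma$ has size $(hr^{\gamma+1/2},\gamma+\frac12)$ on $[r^2,\infty)$. The remaining coefficients are therefore admissible for $\gamma$, and we conclude by uniqueness.
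\end{proof}

\begin{remark}\label{rescale}
The dependence on $r$ can be made explicit. Replace a sequence $P$ of size $(1,\delta)$ by $r^{\delta-n}P_{r^2t}^{(n)}\circ S_{1/r}$. This reduces Lemma \ref{product} and Proposition \ref{fusion} to the scale $1$. On $U$ (with $\delta=5/2$) and on $\Pi A$ (with $\delta=|A|$), its only effect is to replace $\log t$ by $\log t+2\log r$. Every step of the two constructions is multilinear in these data. So, if the rescaled input is polynomial in $\log r$, then so is $r^{\delta-|B|-n}c^{B,n}$. For the same reason, if $X^{(n)}$ is of order $n$ in the parameters for all $n$, then $c^{B,n}$ is of order $n$.
\end{remark}

\section{Main results}\label{secmain}

We now return to a $\Phi^4_3$ measure $\nu$, with arbitrary $\lambda>0$ and $m^2\in\R$.

\subsection{Coherence with the measure}

In \cite{BM25}, coherence means that the ansatz solves a truncated flow equation. Here that property holds by construction, and what has to be proved is that the ansatz is close to the exact force.

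\begin{theorem}\label{coherence}
For every $N\ge2$ and every $\alpha$, the remainder $R_t^N=W_t-p_t*U_t^{\le N}[\phi_t]$ satisfies
\[
\sup_x\|\partial^\alpha R_t^N(x)\|_2\lessapprox\mu^{N-3/2-|\alpha|},\qquad t\le1 .
\]
\end{theorem}

\begin{proof}
Large fields are handled by the following observation. If all moments of a random variable $\Theta$ are bounded uniformly in $\mu$, then splitting according to whether $|\Theta|\le\mu^{-1/2}$ gives, for every $v$,
\begin{equation}\label{split}
\|\Theta R\|_2\le\mu^{-1/2}\|R\|_2+\|\Theta\mathbf 1_{|\Theta|>\mu^{-1/2}}\|_4\|R\|_4\lesssim\mu^{-1/2}\|R\|_2+\mu^v\|R\|_4 .
\end{equation}

\emph{Step 1: the lattice, with $N=2$.} Define $U=U^{(1)}+U^{(2)}$ by \eqref{U12}, with the lattice kernels and the mass $m_\eps^2$. Then $U_0=\nabla V$. By Proposition \ref{exact},
\[
R_t=\E\big[p_t*(U_0[\phi]-U_t[\phi_t])\,\big|\,\phi_t\big].
\]
On a fixed lattice, $\rho_{1,2}$ is therefore bounded and tends to zero at $t=0$. Hence \eqref{volterra} applies.

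All the following bounds are uniform in the lattice. From \eqref{kernels} and \eqref{apriori} we get $\|U_t^{(j)}(x)\|_p\lessapprox\mu^{j-5/2}$ for $j=1,2$. For the last term of \eqref{U12}, we use here that $\|\phi_t(x+y)-\phi_t(x)\|_p\lesssim|y|\mu^{-3/2}$. It follows that $\rho_{1,4}(t)\lesssim\mu^{-5/2}$.

Consider $DU_t^{(j)}(x)\cdot R$ for a random field $R$. The first and last terms of $U^{(2)}$ are linear, and contribute at most $\lessapprox\sup_z(\|R(z)\|_2+\mu\|\nabla R(z)\|_2)$ to its $L^2$ norm. Every other term is an integral of variables $\Theta R(z)$ against a deterministic measure of mass $\lesssim\mu^{j-2}$. Here $\Theta$ is a fixed polynomial in $\mu a_t$ and in two values of $\mu^{1/2}\phi_t$, so that its moments are bounded. We apply this twice. First, by \eqref{flowU},
\[
\cE_t=\cB_t(U^{(2)},U^{(1)})+\cB_t(U^{(1)}+U^{(2)},U^{(2)}),
\]
and H\"older's inequality gives $\|\cE_t(x)\|_2\lessapprox\mu^{-3/2}$. Second, \eqref{split} gives $\|DU_t(x)\cdot R_t\|_2\lesssim\mu^{-3/2}\rho_{1,2}(t)+1$. Thus \eqref{volterra} reads
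\[
\rho_{1,2}(t)\lesssim t^{1/4}(2+|\log t|)^c+\int_0^ts^{-3/4}\rho_{1,2}(s)\,ds .
\]
Gronwall's lemma yields $\rho_{1,2}(t)\lesssim\mu^{1/3}$.

\emph{Step 2: the limit.} Let $G$ be a finite linear combination of variables $e^{i\phi_t(f)}$. By Step 1,
\begin{equation}\label{dual}
\big|\E\big[G\,(\Delta\phi_t+\zeta_t-p_t*U_t^{\le2})(x)\big]\big|\lesssim\mu^{1/3}\|G\|_2
\end{equation}
on the lattice. Fix $t$, and approximate points of $\R^3$ by lattice points. The convergence of the heat kernels and Lemma \ref{moments} show that $G$ and any finite number of values of $\phi_t$, $\Delta\phi_t$ and $\zeta_t$ converge jointly in law, with bounded moments. By \eqref{U12}, $\E[G\,p_t*U_t^{\le2}]$ is a sum of integrals of bounded, pointwise convergent correlations against kernels that converge in $L^1$. For the last term of \eqref{U12}, we divide the increment by $|y|$ and use the kernel $|y|C_t^3$. Hence \eqref{dual} holds under $\nu$. The variables $G$ are dense in $L^2(\sigma(\phi_t))$, so $\sup_x\|R_t^2(x)\|_2\lesssim\mu^{1/3}$ under $\nu$.

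\emph{Step 3: all orders.} We now work under $\nu$, with $U=U^{\le N}$ and $R=R^N$. For $n\ge3$ we have $\|U_t^{(n)}\|_2\lessapprox\mu^{1/2}$, so Step 2 gives $\rho_{0,2}(t)\lesssim\mu^{1/3}$. By \eqref{apriori}, $\rho_{K,4}(t)\lesssim\mu^{-5/2}$ for every $K$. The interpolation inequality $\rho_{k,2}\lesssim\rho_{0,2}^{1-k/K}\rho_{K,2}^{k/K}$, with $K$ large, shows that each $\rho_{k,2}$ is bounded and tends to zero at $t=0$.

By \eqref{flowU} and Lemma \ref{rules}(ii),
\[
\cE_t=\sum_{i,j\le N,\ i+j>N}\cB_t(U^{(i)},U^{(j)})=O_{0,\mu}(\mu^{N-7/2}).
\]
Since $U_t=O_{0,\mu}(\mu^{-3/2})$, there are $k$ and $q$ such that
\[
|DU_t(x)\cdot R_t|\lessapprox\mu^{-3/2}\big(1+\|\phi_t\|_{x,\mu}^{k,4}\big)^q\,\|R_t\|_{x,\mu}^{k,4}.
\]
By \eqref{split} and \eqref{sobolev}, the $L^2$ norm of this expression is $\lessapprox\mu^{-3/2}\rho_{k+2,2}(t)+\mu^N$. Inserting these bounds in \eqref{volterra}, we obtain for every $K\ge k+2$
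\[
\rho_{K,2}(t)\lesssim\mu^{N-3/2}(2+|\log t|)^c+\int_0^ts^{-7/8}\rho_{K,2}(s)\,ds .
\]
We conclude with Gronwall's lemma.
\end{proof}

It follows that the expectation of a product of truncated solutions is almost constant along the flow.

\begin{lemma}\label{transfer}
Let $P_1,\dots,P_k$ be solutions on an interval contained in $(0,1]$, with $P_i$ of size $(h_i,\delta_i)$ at $\x_i$. Suppose that the sets $\x_i$ are at mutual distances $\gtrsim1$. Put $h=\prod h_i$ and $\delta=\sum\delta_i$, and let $N\ge\max(2,\delta)$. Then $f(t)=\E\prod_iP_{i,t}^{\le N}$ satisfies
\[
|f(t)|\lessapprox h\mu^{-\delta},\qquad|f'(t)|\lessapprox h\mu^{N-1-\delta}\le ht^{-1/2}.
\]
\end{lemma}

\begin{proof}
The first bound is H\"older's inequality. For the second, we take expectations in \eqref{ito} and write $W_t=p_t*U_t^{\le N}+R_t^N$. By the Leibniz rule, $f'(t)$ is a sum of expectations of products in which one or two factors are replaced. There are three cases.

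First, $P_i^{\le N}$ can be replaced by
\[
(\partial_t-\Lambda_t)P_i^{\le N}+\cB_t(U^{\le N},P_i^{\le N})=\sum_{j,n\le N,\ j+n>N}\cB_t(U^{(j)},P_i^{(n)}),
\]
which is $O_{\x_i,\mu}(h_i\mu^{N-1-\delta_i})$. Second, it can be replaced by $DP_i^{\le N}\cdot R_t^N$. Then we use the Cauchy--Schwarz inequality and the bound $\big\|\,\|R_t^N\|_{\x_i,\mu}^{K,4}\big\|_2\lessapprox\mu^{N-1}$, which holds for every $K$ by Theorem \ref{coherence} and \eqref{sobolev}. Third, two factors can be replaced by $-\Gamma_t(P_i^{\le N},P_j^{\le N})$. This gains an arbitrary power of $\mu$ by Lemma \ref{rules}(iii).
\end{proof}

\subsection{Renormalisation of the composite fields}

The next statement involves only the field $\phi$ under $\nu$. The auxiliary noise and the non-local ansatz appear only in the proof.

\begin{theorem}\label{composite}
For every monomial $A$, there are polynomials $z_A^B$ in $\lambda$, $m^2$, $r^{-1/2}$ and $\log r$ such that the fields
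\[
[A]_r(x)=A[p_{r^2}*\phi](x)+\sum_{|B|\le|A|-1}z_A^B\,B[p_{r^2}*\phi](x)
\]
have the following property. For every $\Phi^4_3$ measure and all monomials $A_1,\dots,A_k$, the limit
\[
\big\langle[A_1](x_1)\cdots[A_k](x_k)\big\rangle:=\lim_{r\to0}\E\prod_{i=1}^k[A_i]_r(x_i)
\]
exists locally uniformly on the set of pairwise distinct points, and it is smooth there.
\end{theorem}

Since $[\phi]_r=p_{r^2}*\phi$, the correlations of $[\phi]$ are the Schwinger functions of $\nu$.

\begin{proof}
\emph{Step 1: the candidate limit.} Let $\delta=\sum|A_i|$ and $N\ge\max(2,\delta)$. By Lemma \ref{transfer}, the limit
\begin{equation}\label{candidate}
\lim_{t\to0}\E\prod_i\Pi_t^{\le N}A_i(x_i)
\end{equation}
exists locally uniformly. A product $\prod_i\Pi_t^{(n_i)}A_i(x_i)$ has expectation $\lessapprox\mu^{\sum n_i-\delta}$. Thus terms of total order larger than $\delta$ can be added or removed without changing the limit, which in particular does not depend on $N$. A derivative $\partial_x^\alpha\Pi A(x)$ is a solution of size $(1,|A|+|\alpha|)$. Taking $N$ larger, we see that any given derivative in \eqref{candidate} converges locally uniformly. The limit is therefore smooth.

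\emph{Step 2: the counterterms.} Let $X^A$ be the solution whose data at time $r^2$ are the local polynomials
\[
X_{r^2}^{A,(0)}=\Pi_{r^2}^{(0)}A,\qquad X_{r^2}^{A,(n)}=\sum_{|B|\le|A|-n}\kappa^{B,n}\,\Pi_{r^2}^{(0)}B\quad(n\ge1).
\]
Clearly $c^{B,0}(X^A)=\mathbf 1_{B=A}$. Increasing $\kappa^{B,n}$ by one adds $\Pi_t^{(0)}B$ to $X_t^{A,(n)}$. So it increases $c^{B,n}(X^A)$ by one, and changes no other coefficient of order at most $n$. By induction on $n$, we can thus choose the $\kappa^{B,n}$ so that
\[
c^{B,n}(X^A)=0\qquad\text{for }n\ge1,\ |B|+n\le|A| .
\]
At each step, Proposition \ref{fusion} applies with $h=r^{-|A|}$. By Remark \ref{rescale}, $\kappa^{B,n}$ is $r^{|B|+n-|A|}$ times a polynomial in $\lambda$, $m^2$ and $\log r$. Taking $\gamma=|A|$, we find that $Y^A=X^A-\Pi A$ has size $(r^{1/2},|A|+\frac12)$ on $[r^2,\infty)$.

Let $P^A=\sum_nX_{r^2}^{A,(n)}$, which is a finite sum, and define
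\[
[A]_r(x)=\E\big[P^A[\phi_{r^2}](x)\,\big|\,\phi\big].
\]
By Example \ref{exeval} and Wick's theorem, this has the announced form.

\emph{Step 3: convergence.} By Wick's theorem for $Z_{r^2}$, the difference between $\E\prod_i[A_i]_r(x_i)$ and $\E\prod_iP^{A_i}[\phi_{r^2}](x_i)$ is a finite sum of terms that contain a derivative of $p_{r^2}*C_{r^2}$ at some $x_i-x_j\ne0$. This factor is smaller than any power of $r$, and the others are bounded by a fixed power. The difference thus tends to zero.

Now take $N\ge\delta+k+2$ and write $P^{A_i}=\Pi_{r^2}^{\le N}A_i+(Y_{r^2}^{A_i})^{\le N}$. We expand the product, and apply Lemma \ref{transfer} on $[r^2,1]$ to each term that contains some $Y^{A_i}$. Such a term is bounded by $|f(1)|+\int_{r^2}^1|f'|\lessapprox r^{1/2}$. The remaining term converges to \eqref{candidate}.
\end{proof}

As a check on the definitions, we recover the field equation. From now on, $\Sigma$ denotes a possibly empty product $[A_1'](y_1)\cdots[A_l'](y_l)$, and $\Sigma_t=\prod_j\Pi_t^{\le N}A_j'(y_j)$.

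\begin{proposition}
At pairwise distinct points,
\[
(-\Delta_x+m^2+c_0\lambda^2)\langle\phi(x)\,\Sigma\rangle+\lambda\langle[\phi^3](x)\,\Sigma\rangle=0 .
\]
\end{proposition}

\begin{proof}
By \eqref{phiU}, we have $-\Delta\Pi\phi+U=-\Delta\phi+p_t*U$. For $N$ large, the left-hand side is therefore the limit as $t\to0$ of
\[
\E\big[(-\Delta\phi_t+p_t*U_t^{\le N})(x)\,\Sigma_t\big]=\E[\zeta_t(x)\Sigma_t]-\E[R_t^N(x)\Sigma_t].
\]
The last term tends to zero by Theorem \ref{coherence}. By \eqref{zeta}, the other one equals $\E[D\Sigma_t\cdot p_t(\cdot-x)]$. This is smaller than any power of $t$, since $x$ differs from all the $y_j$.
\end{proof}

\subsection{The operator product expansion}

Let $\A=(A_1,\dots,A_k)$ be a list of monomials, with $|\A|=\sum_i|A_i|$, and let $\x=(x_1,\dots,x_k)$ be pairwise distinct. With the notation of Proposition \ref{fusion}, we define
\[
c_\A^{B,n}(\x)=c^{B,n}\big(\Pi A_1(x_1)\star\dots\star\Pi A_k(x_k)\big).
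\]
This definition makes no reference to a measure.

\begin{example}
For $\A=(\phi,\phi)$, the order zero of the product is $\phi(x_1)\phi(x_2)+C_t(x_1-x_2)$. Letting $t\to\infty$, we find $c_\A^{1,0}=1/(4\pi|x_1-x_2|)$. For quadratic $B$, the $c_\A^{B,0}$ are the Taylor coefficients of $\phi(x_1)\phi(x_2)$. These are the coefficients of the massless free field.
\end{example}

\begin{theorem}\label{ope}
The coefficients $c_\A^{B,n}$ have the following properties.
\begin{enumerate}
\item[(i)] They are smooth in $\x$, covariant under $O(3)$, and polynomial of order $n$ in $(\lambda,m^2)$. Moreover, $r^{|\A|-|B|-n}c_\A^{B,n}(r\x)$ is a polynomial in $\log r$.
\item[(ii)] For every $\Phi^4_3$ measure, every $\gamma\in\frac12\Z$ and every $\Sigma=\prod_j[A_j'](y_j)$, there is $c$ such that, as $r\to0$,
\[
\Big\langle\prod_{i=1}^k[A_i](rx_i)\,\Sigma\Big\rangle=\sum_{|B|+n\le\gamma}c_\A^{B,n}(r\x)\,\big\langle[B](0)\,\Sigma\big\rangle+O\big(r^{\gamma+\frac12-|\A|}|\log r|^c\big).
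\]
\item[(iii)] For every $\gamma\in\frac12\Z$, every monomial $B'$ and every $n$, there is $c$ such that, as $r\to0$,
\[
c_{(\A,\A')}^{B',n}(r\x,\y)=\sum_{\substack{|B|+j\le\gamma\\ j\le n}}c_\A^{B,j}(r\x)\,c_{(B,\A')}^{B',n-j}(0,\y)+O\big(r^{\gamma+\frac12-|\A|}|\log r|^c\big).
\]
\end{enumerate}
The bounds are uniform when $\x$ and $(0,\y)$ range over compact sets of configurations of pairwise distinct points.
\end{theorem}

\begin{proof}
Let $X=\Pi A_1(rx_1)\star\dots\star\Pi A_k(rx_k)$. By Lemma \ref{product}, it has size $(1,|\A|)$ at $r\x$ on $(0,r^2]$. By Lemma \ref{rules}(i), Proposition \ref{fusion} applies to it with $h=r^{-|\A|}$.

(i) The dependence on $r$ and on the parameters is given by Remark \ref{rescale}. A derivative in $x_i$ replaces $\Pi A_i(x_i)$ by a solution of size $(1,|A_i|+1)$, to which Lemma \ref{product} and Proposition \ref{fusion} apply as well. We can therefore differentiate under the integrals that define $J$ and \eqref{cdef}, which proves smoothness. The operator $\cL$ and the maps $M_\gamma$ commute with $O(3)$. By uniqueness, so do the linear extension of $\Pi$, the product $\star$ and the map $X\mapsto\sum_Bc^{B,n}(X)B$.

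(ii) By (i), the statement for a given $\gamma$ implies it for all smaller ones. We may thus assume $\gamma\ge|\A|$. Let $Y$ be given by \eqref{Y}, and put $h_r=r^{\gamma+1/2-|\A|}$. We claim that
\begin{equation}\label{Yglobal}
Y\text{ has size }(h_r,\gamma+\tfrac12)\text{ at }r\x\cup\{0\}\text{ on the whole interval }(0,1].
\end{equation}
For $\mu\ge r$, this is Proposition \ref{fusion}. For $\mu\le r$, we bound the terms of \eqref{Y} separately. At order $n$, each of them is
\[
O_{r\x\cup\{0\},\mu}\big(r^{-|\A|}\mu^n(r/\mu)^e\big),
\]
with $e=|\A|$ for $X$ and $e=|B|+j$ for the others. Since $e\le\gamma+\frac12$ and $r/\mu\ge1$, the claim follows.

Take $N\ge\gamma+|\A'|+2$ and let $f(t)=\E[Y_t^{\le N}\Sigma_t]$. For small $r$, the set $r\x\cup\{0\}$ is at distance $\gtrsim1$ from the $y_j$. Lemma \ref{transfer} and \eqref{Yglobal} give
\[
|f(0^+)|\le|f(1)|+\int_0^1|f'(t)|\,dt\lessapprox h_r .
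\]
It remains to identify $f(0^+)$ for fixed $r$. By Lemma \ref{product}, $X^{\le N}$ differs from $\prod_i\Pi^{\le N}A_i(rx_i)$ by terms of total order larger than $N$ and by terms that decay faster than any power of $\mu$. By Step 1 in the proof of Theorem \ref{composite}, we get
\[
\E[X_t^{\le N}\Sigma_t]\to\Big\langle\prod_i[A_i](rx_i)\,\Sigma\Big\rangle .
\]
Similarly, $(\tau^j\Pi B)^{\le N}=\Pi^{\le N-j}B$ with $N-j\ge|B|+|\A'|$, so this term contributes $\langle[B](0)\,\Sigma\rangle$. Hence $f(0^+)$ is the remainder in (ii).

(iii) We may again assume $\gamma\ge|\A|$. By \eqref{Yglobal} and Lemma \ref{product} at scale $1$, every order of the solution
\[
X'=Y\star\Pi A_1'(y_1)\star\dots\star\Pi A_l'(y_l)
\]
is $O_{0,1}(h_r)$ at $t=1$. Proposition \ref{fusion} at scale $1$ gives $|c^{B',n}(X')|\lessapprox h_r$. On the other hand, $\star$ is multilinear and associative. By the uniqueness in Proposition \ref{fusion}, $c^{B',n}(\tau^jP)$ equals $c^{B',n-j}(P)$ for $j\le n$ and vanishes for $j>n$. Inserting \eqref{Y}, we see that $c^{B',n}(X')$ is the remainder in (iii).
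\end{proof}

\begin{remark}
With $\Sigma=1$ and $A_i=\phi$, the theorem gives a complete short distance expansion of every Schwinger function in powers of $r$ and $\log r$. The measure enters only through the numbers $\langle[B](0)\rangle$. Any singularity of this expansion in $(\lambda,m^2)$, for instance at a phase transition, is carried by these one-point functions.
\end{remark}

\begin{remark}
The expansion is asymptotic, as in Wilson's formulation. We do not track the growth of the constants with $\gamma$, and we make no claim that the full series converges.
\end{remark}

\end{document}
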